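\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\bN{\mathbb N} \def\bQ{\mathbb Q} \def\bR{\mathbb R} \def\bZ{\mathbb Z}
\def\ba{\mathbf a} \def\bc{\mathbf c} \def\be{\mathbf e} \def\bm{\mathbf m}
\def\bq{\mathbf q} \def\br{\mathbf r} \def\bu{\mathbf u} \def\bw{\mathbf w}
\def\bx{\mathbf x} \def\bzero{\mathbf 0}
\def\bA{\mathbf A} \def\bB{\mathbf B} \def\bE{\mathbf E} \def\bF{\mathbf F}
\def\bP{\mathbf P} \def\bS{\mathbf S}
\def\balp{{\boldsymbol\alpha}} \def\bgam{{\boldsymbol\gamma}}
\def\cG{\mathcal G} \def\cT{\mathcal T}
\def\ord{\mathrm{ord}}

\begin{document}

\title[Littlewood's conjecture along the odd numbers]{Littlewood's conjecture fails along the odd numbers for badly approximable numbers}
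\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J13, 11J20, 11J61, 11J70}
\keywords{Littlewood's conjecture, inhomogeneous diophantine approximation, badly approximable numbers, lacunary series}

\begin{abstract}
The numbers $\alpha = \sum_{l \ge 0} 2^{-2^l}$ and $\beta = \sum_{l \ge 0} (-1)^l 2^{-2^l}$ have bounded partial quotients. We prove that $n \| n\alpha \| \cdot \| n \beta \| > 2^{-20}$ for every odd positive integer $n$. More generally, in every dimension and for every modulus $b \ge 2$, we exhibit rationally independent badly approximable numbers for which Littlewood's conjecture fails along the integers not divisible by $b$, and in particular along the primes. The same numbers violate the inhomogeneous Littlewood conjecture, even if one coordinate is left homogeneous. That conjecture was recently refuted by Moshchevitin, by means of very good rational approximations. We prove an inequality for formal power series, and use the absence of cycles in an associated graph to transfer it to the real numbers at the cost of a constant factor.
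\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

\subsection{Results}

Let $k \ge 2$ and $\balp, \bgam \in \bR^k$. This article concerns the statement
\begin{equation} \label{basic}
\liminf_{n \to \infty} n \| n \alpha_1 - \gamma_1 \| \cdots \| n \alpha_k - \gamma_k \| = 0.
\end{equation}
Littlewood's conjecture predicts \eqref{basic} for every $\balp$ when $\bgam = \bzero$. For typical $\balp$ there is room to spare, as Gallagher \cite{Gal1962} showed that a factor of $(\log n)^k$ may then be inserted. Following work on the plane \cite{BHV2020, Cho2018}, Chow and Technau \cite{CT2019} obtained the same gain on fibres. They fix $\alpha_1, \ldots, \alpha_{k-1}$, subject to a diophantine condition, allow arbitrary shifts $\gamma_1, \ldots, \gamma_{k-1}$, take $\gamma_k = 0$, and treat almost all $\alpha_k$.

The question behind such results is whether `almost all' becomes `all' once the logarithms are given up. Its inhomogeneous form goes back to Cassels \cite{Cas1959}, and is stated as a conjecture in \cite[Conjecture 1.3]{CJ2026}. Shapira \cite{Sha2011} proved that almost every pair satisfies \eqref{basic} for all shifts at once. Very recently, Moshchevitin \cite{Mos2026} found counterexamples with $k=2$ and with $1, \alpha_1, \alpha_2$ linearly independent over $\bQ$. His construction uses very good rational approximations.

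Littlewood's conjecture, however, is a problem about \emph{badly approximable} numbers, namely those $\alpha$ for which $\inf_{n \ge 1} n \| n \alpha \| > 0$. If some $\alpha_i$ is not of this type, then the conjecture holds trivially. For badly approximable numbers, the results that we know of are positive: given one such number, there is a full-dimensional set of badly approximable partners for which \eqref{basic} holds, both without shifts \cite{PV2000} and with them \cite{CZ2021, HJK2014}. We show that there are exceptions, and that they occur among the most familiar numbers with bounded partial quotients. It is enough to prescribe the parity of $n$.

\begin{thm} \label{explicit}
Let
\[
\alpha = \sum_{l=0}^\infty 2^{-2^l}, \qquad \beta = \sum_{l=0}^\infty (-1)^l \, 2^{-2^l}.
\]
Then for every odd $n \in \bN$ we have
\[
n \| n \alpha \| \cdot \| n \beta \| > 2^{-20}.
\]
Moreover
\[
\inf_{n \in \bN} n \| n \alpha - \alpha/4 \| \cdot \| n \beta \| > 0.
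\]
\end{thm}

This is a special case of two results valid in any dimension and any base. For $1 \le h \le k$, let
\[
\bu_h = (\underbrace{1, \ldots, 1}_{h}, \underbrace{-1, \ldots, -1}_{k-h}).
\]
These vectors form a basis of $\bQ^k$. The set $U_k = \{ \pm \bu_1, \ldots, \pm \bu_k \}$ comprises the vectors in $\{ \pm 1\}^k$ with at most one change of sign, so in particular $U_2 = \{ \pm 1 \}^2$. We call a sequence $\ba_0, \ba_1, \ldots \in U_k$ \emph{admissible} if, for each $h$, we have $\ba_l = \pm \bu_h$ for infinitely many $l$. Given such a sequence and an integer $b \ge 2$, put
\begin{equation} \label{AlphaDef}
\balp = (\alpha_1, \ldots, \alpha_k) = \sum_{l=0}^\infty b^{-2^l} \ba_l.
\end{equation}
For an integer $v \ge 0$, let $Q_v$ be the least power of two such that each of $\bu_1, \ldots, \bu_k$ occurs, up to sign, among the $\ba_l$ with $v + 2 \le 2^l < Q_v$.

\begin{thm} \label{main}
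Let $k, b \ge 2$, let $(\ba_l)$ be admissible, and define $\balp$ by \eqref{AlphaDef}. Then $\alpha_1, \ldots, \alpha_k$ are badly approximable, and $1, \alpha_1, \ldots, \alpha_k$ are linearly independent over $\bQ$. If $n \in \bN$, and $b^v$ is the highest power of $b$ dividing $n$, then
\begin{equation} \label{MainIneq}
n \| n \alpha_1 \| \cdots \| n \alpha_k \| > \frac1{4 (8kb)^k b^{Q_v}}.
\end{equation}
\end{thm}

\noindent The new assertion is \eqref{MainIneq}. That series of this shape have bounded partial quotients goes back to Kmo\v{s}ek and Shallit \cite{Sha1979}, and with signs to van der Poorten and Shallit \cite{vdPS1992}. We recover this along the way.

Thus, if $D \subseteq \bN$ contains no multiple of some integer $b \ge 2$, then Littlewood's conjecture with $n$ restricted to $D$ is false in every dimension, and false for rationally independent badly approximable numbers. One may take for $D$ the primes, the squarefree numbers, or any non-zero residue class.

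\begin{thm} \label{shifts}
Let $\balp$ be as in Theorem \ref{main}, and let $K \in \bN$. For $l \ge 0$, let $\bc_l = (c_{l,1}, \ldots, c_{l,k})$ be a vector of distinct integers in $[0, b^K/2)$. Suppose that $c_{l,1}, \ldots, c_{l,k-1} > 0$ for all $l$, and that $c_{l,k}$ is either positive for all $l$ or zero for all $l$. Put
\[
\bgam = b^{-K} \sum_{l=0}^\infty b^{-2^l} \bc_l.
\]
Then
\[
\inf_{n \in \bN} n \| n \alpha_1 - \gamma_1 \| \cdots \| n \alpha_k - \gamma_k \| > 0.
\]
\end{thm}

\noindent When $k = 2$ and $\gamma_2 = 0$, the hypotheses of \cite[Theorem 1.2]{CT2019} are met. The words `almost all' in that theorem therefore cannot be replaced by `all badly approximable', even if both logarithms are discarded.

The freedom in the choice of $\ba_l$ and $\bc_l$ has the following consequences.

\begin{cor} \label{many} \leavevmode
\begin{enumerate}[(i)]
\item For each $k \ge 2$ there exist algebraically independent real numbers $\alpha_1, \ldots, \alpha_k, \gamma_1, \ldots, \gamma_k$, with $\alpha_1, \ldots, \alpha_k$ badly approximable, for which \eqref{basic} is false.
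\item There is an uncountable set of badly approximable numbers such that any distinct elements $\alpha_1, \ldots, \alpha_k$ satisfy
\[
\inf_{n \ \mathrm{odd}} n \| n \alpha_1 \| \cdots \| n \alpha_k \| > 0.
\]
\end{enumerate}
\end{cor}

For $v = 0$, the inequality \eqref{MainIneq} is sharp up to the constant. Indeed, consecutive convergents to $\alpha_1$ have coprime denominators, so $n \| n \alpha_1 \| < 1$ for infinitely many $n$ not divisible by $b$.

We do not settle Littlewood's conjecture itself. Our vectors satisfy it, since $\| n \alpha_i \| \le 2/n$ for all $i$ when $n = b^{2^l}$. What Theorem \ref{main} shows is that any sequence of integers witnessing the conjecture for $\balp$ must tend to zero $b$-adically. No proof of the conjecture can therefore supply denominators in a prescribed non-zero residue class.

\subsection{Techniques}

The analogue of Littlewood's conjecture for formal power series over an infinite field is false. This was shown by Davenport and Lewis \cite{DL1963}, and Baker \cite{Bak1964} gave explicit examples in characteristic zero. It is tempting to substitute an integer for the variable. The obstacle is that degrees take no account of the sizes of the coefficients, and the coefficients of the relevant polynomials usually grow rapidly.

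Our proof has two parts. The first concerns the series
\[
\bA(t) = \sum_{l = 0}^\infty t^{-2^l} \ba_l.
\]
Apart from finitely many terms, this is a series in $t^Q$, where $Q$ is a fixed power of two. Sorting exponents by their residues modulo $Q$ splits one simultaneous approximation into several. We show that $k+1$ of the pieces have a non-zero determinant, by inspecting its lowest-order term, and this limits the quality of the approximation. Arguments with a non-vanishing determinant are classical in this subject, see for instance \cite{Bak1964}. Series compatible with the substitution $t \mapsto t^2$ also underlie the counterexamples to the $t$-adic Littlewood conjecture found by Adiceam, Nesharim and Lunnon \cite{ANL2021} and by Lai and Sprang \cite{LS2026}.

By duality, the first part provides a small linear form in the components of $\bA$ for every choice of the degrees of its $k$ polynomial coefficients. The second part controls the sizes of the rational numbers in these polynomials. They solve a linear system whose pattern is the graph joining $p \ge 0$ to $j \ge 1$ whenever $p + j$ is a power of two. This graph is a forest, and we prune an arbitrary solution to one with entries in $\{0, \pm \frac12, \pm 1\}$. The underlying principle is the standard fact that a $\{0, \pm 1\}$-matrix whose bipartite graph is a forest is totally unimodular, see \cite{Sch1986} for background. For a single series, the convergents are known to have coefficients $0, \pm 1$, see \cite{ALMPS1996}. The point here is to handle $k$ series together, uniformly in $k$ independent degree parameters. We may then put $t = b$.

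\subsection{Open problems}

\subsubsection{Badly approximable vectors}

Each $\alpha_i$ is badly approximable, but the vector $\balp$ is very well approximable. Can $n \| n \alpha_1 \| \cdot \| n \alpha_2 \|$ be bounded away from zero on the odd numbers if $(\alpha_1, \alpha_2)$ is a badly approximable vector?

\subsubsection{The small multiplicative exponent case}

The multiplicative exponent of our $(\alpha_1, \ldots, \alpha_{k-1})$ is at least $k-1$, whereas \cite[Theorem 1.2]{CT2019} requires it to be less than $\frac{k-1}{k-2}$. For $k \ge 3$, we do not know whether \eqref{basic} can fail with $\gamma_k = 0$ under that hypothesis.

\subsubsection{Other sets of denominators}

Our method does not apply to sets containing a multiple of every integer, such as the shifted primes $p - 1$. Does Littlewood's conjecture fail along the shifted primes?

\subsection{Organisation}

In \S \ref{formal}, we set up the linear system and solve it over $\bQ$. We find solutions with bounded entries in \S \ref{forest}, and convert them into inequalities for real numbers in \S \ref{transfer}. Theorem \ref{main} is proved in \S \ref{homogeneous}. In \S \ref{inhomogeneous} we prove Theorem \ref{shifts}, and deduce Theorem \ref{explicit} and Corollary \ref{many}.

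\subsection{Notation}

We write $\bN = \{1,2,\ldots\}$, and $\| x \|$ is the distance from $x \in \bR$ to $\bZ$. Vectors are set in bold, and $\be_1, \ldots, \be_k$ is the standard basis of $\bQ^k$. For a non-zero $F \in \bQ((t^{-1}))$, the largest exponent of $t$ occurring in $F$ is $\deg F$. If $F$ is a Laurent polynomial, then the smallest is $\ord\, F$. We put $\deg 0 = -\infty$ and $\ord\, 0 = \infty$. The letters $p$ and $j$ are integer indices. Throughout, we fix $b \ge 2$, $k \ge 1$ and an admissible sequence $(\ba_l)$. The value $k=1$ is permitted in \S\S \ref{formal}--\ref{transfer}.

\section{Formal power series and a determinant}
\label{formal}

Let $\bm = (m_1, \ldots, m_k)$ be a vector of non-negative integers. For $j \in \bN$, write
\[
I_j = \{ i : m_i \ge j \}.
\]
Let $X(\bm)$ be the finite-dimensional $\bQ$-vector space of sequences $x = (\bx_j)_{j \in \bN}$ in which $\bx_j \in \bQ^k$ has zero coordinates outside $I_j$. The \emph{support} of $x$ is $\{ j : \bx_j \ne \bzero\}$. For $p \in \bZ$, define a linear functional on $X(\bm)$ by
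\[
\lambda_p(x) = \sum_{\substack{l \ge 0, \ j \ge 1 \\ p + j = 2^l}} \ba_l \cdot \bx_j.
\]
These functionals arise from the identity
\begin{equation} \label{expand}
\Bigl( \sum_{j \ge 1} b^j \bx_j \Bigr) \cdot \balp = \sum_{p \in \bZ} \lambda_p(x) b^{-p}.
\end{equation}
Given integers $0 \le v \le M$, we wish to solve
\begin{equation} \label{system}
x \in X(\bm), \qquad \lambda_v(x) \ne 0, \qquad \lambda_p(x) = 0 \quad (v < p \le M).
\end{equation}

The basis dual to $\bu_1, \ldots, \bu_k$ is given by
\begin{equation} \label{dual}
\bw_h = \frac{\be_h - \be_{h+1}}2 \quad (1 \le h < k), \qquad \bw_k = \frac{\be_1 + \be_k}2.
\end{equation}
Let $Q \ge Q_v$ be a power of two. For $1 \le h \le k$, let $s_h$ be the largest power $2^l < Q$ for which $\ba_l = \pm \bu_h$, and put $s_0 = 0$. Then
\begin{equation} \label{sRange}
v + 2 \le s_h \le Q/2 \qquad (1 \le h \le k),
\end{equation}
and $s_0, \ldots, s_k$ are distinct modulo $Q$. Define
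\begin{equation} \label{JDef}
J = \{ j \in \bN : j \equiv s_h - v \bmod Q \text{ for some } h \in \{0, \ldots, k\} \}.
\end{equation}
The least positive elements of these residue classes are $Q - v$ and $s_h - v$ ($1 \le h \le k$), so $1 \notin J$.

\begin{lemma} [Rational solutions] \label{rational}
If $0 \le v \le M$ and
\[
m_1 + \cdots + m_k \ge M + Q,
\]
then \eqref{system} has a solution supported in $J$.
\end{lemma}

\begin{proof}
Suppose not. Then, on the subspace of $X(\bm)$ consisting of sequences supported in $J$, the functional $\lambda_v$ is a linear combination of $\lambda_{v+1}, \ldots, \lambda_M$. Hence there are rational numbers $y_v = 1, y_{v+1}, \ldots, y_M$ such that $\sum_p y_p \lambda_p$ vanishes on this subspace. Put
\[
N(t) = \sum_{p = v}^M y_p t^p, \qquad \bA(t) = \sum_{l = 0}^\infty t^{-2^l} \ba_l,
\]
and write
\[
N \bA = \bP + \bE,
\]
where $\bP \in \bQ[t]^k$ and $\bE = (E_1, \ldots, E_k)$ involves only negative powers of $t$. Let $j \in J$ and $i \in I_j$. The value of $\sum_p y_p \lambda_p$ at the sequence whose only non-zero term is $\bx_j = \be_i$ is the coefficient of $t^{-j}$ in $E_i$. This coefficient is therefore zero.

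For a Laurent series $F$ and $0 \le h \le k$, let $F^{[h]}$ be the sum of the terms of $F$ whose exponents are congruent to $v - s_h$ modulo $Q$. We apply this operation to vectors coordinatewise. By \eqref{JDef} and the previous paragraph, we have
\begin{equation} \label{degrees}
\deg N^{[h]} \le M, \qquad \deg E_i^{[h]} < -m_i \qquad (0 \le h \le k, \ 1 \le i \le k).
\end{equation}

Next, decompose $\bA = \bS + \bB$, where
\[
\bS = \sum_{2^l < Q} t^{-2^l} \ba_l,
\]
and put $\bF = \bP - N \bS \in \bQ[t, t^{-1}]^k$. Then $\bF = N \bB - \bE$. All exponents occurring in $\bB$ are multiples of $Q$, so
\begin{equation} \label{pieces}
\bF^{[h]} = N^{[h]} \bB - \bE^{[h]} \qquad (0 \le h \le k).
\end{equation}
Let $\Delta \in \bQ[t,t^{-1}]$ be the determinant of the matrix with rows $(N^{[h]}, \bF^{[h]})$, for $0 \le h \le k$. By \eqref{pieces}, subtracting multiples of the first column from the others turns these rows into $(N^{[h]}, -\bE^{[h]})$. Now \eqref{degrees} gives
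\begin{equation} \label{upper}
\deg \Delta < M - (m_1 + \cdots + m_k).
\end{equation}

To bound $\deg \Delta$ from below, put $G_0 = N$ and $G_g = \bw_g \cdot \bF$ for $1 \le g \le k$. We claim that
\begin{equation} \label{orders}
\ord\, G_g = v - s_g \qquad (0 \le g \le k).
\end{equation}
This is clear for $g = 0$. If $g \ge 1$, then $\bw_g \cdot \bS$ is a sum of terms $\pm t^{-2^l}$, one for each $2^l < Q$ with $\ba_l = \pm \bu_g$. Its order is therefore $-s_g$, and $N \, \bw_g \cdot \bS$ has order $v - s_g$. This is negative, by \eqref{sRange}, whereas $\bw_g \cdot \bP$ is a polynomial. The claim follows.

As $s_0, \ldots, s_k$ are distinct modulo $Q$, we see from \eqref{orders} that
\[
\ord\, G_g^{[g]} = v - s_g, \qquad \ord\, G_g^{[h]} > v - s_g \quad (h \ne g).
\]
In the expansion of $\det (G_g^{[h]})_{0 \le g, h \le k}$, the diagonal term thus has strictly smaller order than any other. This determinant is a non-zero rational multiple of $\Delta$, since $\bw_1, \ldots, \bw_k$ is a basis. Hence $\Delta \ne 0$ and
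\[
\deg \Delta \ge \ord\, \Delta = \sum_{g=0}^k (v - s_g) > -Q,
\]
the last step holding because $s_1, \ldots, s_k$ are distinct powers of two below $Q$. Comparing this with \eqref{upper} yields $m_1 + \cdots + m_k < M + Q$, contrary to our hypothesis.
\end{proof}

\section{The structure of the linear system}
\label{forest}

Let $\cG$ be the bipartite graph with a vertex for each integer $p \ge 0$, called a \emph{row}, and a vertex for each $j \in \bN$, called a \emph{column}. The row $p$ is joined to the column $j$ if $p + j = 2^l$ for some $l \ge 0$. Given $x \in X(\bm)$, we say that this edge \emph{carries} the value $\ba_l \cdot \bx_j$. For $p \ge 0$, the number $\lambda_p(x)$ is then the sum of the values carried by the edges at the row $p$.

\begin{lemma} \label{acyclic}
The graph $\cG$ has no cycles.
\end{lemma}

\begin{proof}
Order the vertices by size, placing the column $j$ just below the row $j$. The neighbours of the column $j$ that lie below it correspond to the powers of two in $[j, 2j)$. The neighbours of the row $p$ that lie below it correspond to the powers of two in $(p, 2p]$. Each vertex therefore has at most one lower neighbour, while the highest vertex of a cycle would have two.
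\end{proof}

The following lemma is the step that lets us pass to the real numbers.

\begin{lemma} [Bounded solutions] \label{pruning}
Suppose that \eqref{system} has a solution $\tilde x$. Then it has a solution $x$, whose support $T$ is contained in that of $\tilde x$, with the following properties.
\begin{enumerate}[(i)]
\item If $j \in T$, then either $I_j = \{ i \}$ and $\bx_j = \pm \be_i$, or $\bx_j = (\pm \be_i \pm \be_{i'})/2$ for some distinct $i, i' \in I_j$.
\item We have $\ba_l \cdot \bx_j \in \{0, \pm 1\}$ for all $l$ and $j$.
\item We have $\lambda_v(x) = 1$, and $|\lambda_p(x)| \le 1$ for all $p > M$.
\item Every row has at most two neighbours in $T$.
\item If $v = 0$, then $T$ contains a power of two $j_0$, and every element of $T$ is an odd multiple of $j_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a column $j$ with $d = |I_j| \ge 1$, and identify the vectors supported on $I_j$ with $\bQ^d$, preserving the order of the coordinates. Deleting coordinates cannot create changes of sign, so the restriction of each $\ba_l$ to $I_j$ lies in $U_d$. If $p + j = 2^l$, and this restriction is $\pm \bu_h \in \bQ^d$, then we give the edge from $p$ to $j$ the \emph{colour} $h$.

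Call an edge \emph{live} if it carries a non-zero value for $\tilde x$, and call a row $p$ \emph{constrained} if $v < p \le M$. We have three observations:
\begin{itemize}
\item two edges of the same colour at the same column are either both live or both not;
\item there is a live edge at the row $v$;
\item a constrained row with a live edge has at least two.
\end{itemize}

We grow a tree $\cT \subset \cG$ from the row $v$, beginning with one live edge at that row. Suppose that a column $j$ has just been reached along a live edge, of colour $h(j)$. For every other edge of colour $h(j)$ from $j$ to a constrained row $p$, we add this edge to $\cT$. It is live, so there is a second live edge at $p$. We add exactly one such edge, and thereby reach another column. By Lemma \ref{acyclic}, no vertex is reached twice. There are finitely many constrained rows, so the process stops. Let $T$ be the set of columns of $\cT$. Each of them meets a live edge, and so lies in the support of $\tilde x$.

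Put $\bx_j = \bzero$ for $j \notin T$. For $j \in T$, put $\bx_j = \pm \bw_{h(j)}$, where $\bw_{h(j)}$ is the vector \eqref{dual} in dimension $d = |I_j|$, regarded as supported on $I_j$. When $d = 1$, this is a standard basis vector. Properties (i) and (ii) now hold for any choice of signs. For $x$, the edges of colour $h(j)$ at $j \in T$ carry $\pm 1$, and the remaining edges at $j$ carry $0$. Working outwards from the row $v$, we choose the signs so that the first edge carries $1$, and so that the two edges of $\cT$ at each of its constrained rows carry opposite values. This is possible because each choice of sign is used to meet one condition, at the row from which the column was reached.

It remains to examine the rows. First let $p$ be a row of $\cT$. Any edge from $p$ to $T$ belongs to $\cT$, for otherwise it would complete a cycle. Hence the row $v$ has one neighbour in $T$, with $\lambda_v(x) = 1$, and any other row $p$ of $\cT$ has two, with $\lambda_p(x) = 0$.

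Now let $p$ be a row outside $\cT$. As $\cT$ is connected and $\cG$ has no cycles, this row has at most one neighbour $j \in T$, and so $|\lambda_p(x)| \le 1$. If $p$ is constrained, then the edge from $p$ to $j$ cannot have colour $h(j)$, since otherwise $p$ would have been added to $\cT$. In that case $\lambda_p(x) = 0$. We conclude that $x$ solves \eqref{system} and satisfies (iii) and (iv).

Finally, suppose that $v = 0$. The neighbour $j_0 \in T$ of the row $0$ is a power of two. Two positive integers whose sum is a power of two have the same $2$-adic valuation. Removing the leaf $0$ from $\cT$ leaves a connected graph, so all elements of $T$ have the same valuation as $j_0$. This proves (v).
\end{proof}

For a single series, the system can be solved with a loss that does not depend on $v$.

\begin{lemma} \label{single}
Let $k = 1$, $0 \le v \le M$ and $m_1 = M+1$. Then \eqref{system} has a solution.
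\end{lemma}

\begin{proof}
For $m \ge 0$, let $\cG_m$ be the subgraph of $\cG$ on the rows $0, \ldots, m-1$ and the columns $1, \ldots, m$. We show by induction that it has a perfect matching. For $m \ge 1$, let $s$ be the power of two in $[m, 2m)$, and match the column $j$ with the row $s - j$ for $s - m < j \le m$. The unmatched vertices are those of $\cG_{s-m}$, and $s - m < m$.

The perfect matching is unique, as the symmetric difference of two would contain a cycle. With $m = M+1$, the determinant of the functionals $\lambda_0, \ldots, \lambda_M$ in the variables $\bx_1, \ldots, \bx_{M+1}$ therefore has exactly one non-zero term. Their values can thus be prescribed arbitrarily.
\end{proof}

\section{Transference to the real numbers}
\label{transfer}

Let $x$ and $T$ be as in Lemma \ref{pruning}, and put
\begin{equation} \label{qDef}
\bq = (q_1, \ldots, q_k) = \sum_{j \in T} b^j \bx_j.
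\end{equation}
By property (i), we have
\begin{equation} \label{qSize}
2 \bq \in b \bZ^k, \qquad |q_i| < 2 b^{m_i}, \qquad q_i = 0 \ \text{ if } m_i = 0.
\end{equation}
By property (ii), the numbers $\lambda_p(x)$ are integers for all $p \in \bZ$, and they vanish when $-p$ is large. Hence \eqref{expand}, \eqref{system} and property (iii) give
\begin{equation} \label{qAlpha}
b^v \, \bq \cdot \balp = 1 + bz + \theta, \qquad z \in \bZ, \qquad |\theta| \le \sum_{p > M} b^{v-p} \le b^{v - M}.
\end{equation}

\begin{lemma} [Transference] \label{real}
Assume that $k = 1$ or $1 \notin T$. Let $n \in \bN$, and suppose that $b^v$ is the highest power of $b$ dividing $n$. Then
\[
n b^{-M} + 2 \sum_{i :\, m_i \ge 1} b^{m_i} \| n \alpha_i \| \ge \frac12.
\]
\end{lemma}

\begin{proof}
Write $n = b^v n'$, and choose $\br \in \bZ^k$ with $|n \alpha_i - r_i| = \| n \alpha_i \|$ for all $i$. By \eqref{qAlpha}, we have
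\[
W := n'(1 + bz) - \bq \cdot \br = \bq \cdot (n \balp - \br) - n' \theta.
\]
In view of \eqref{qSize} and the bound $|n' \theta| \le n b^{-M}$, it suffices to show that $|W| \ge 1/2$. Since $2W \in \bZ$, we need only check that $W \ne 0$.

If $b$ is odd, then $2W \equiv 2n' \not\equiv 0 \bmod b$. If $k = 1$, then the $\bx_j$ are integers, so $\bq \in b\bZ$. If $b$ is even and $1 \notin T$, then $b^j/2$ is a multiple of $b$ for each $j \in T$, so $\bq \in b \bZ^k$. In the last two cases, the number $W$ is an integer congruent to $n'$ modulo $b$, and is again non-zero.
\end{proof}

\begin{cor} [Bad approximability] \label{bad}
For $1 \le i \le k$ and $n \in \bN$, we have
\[
n \| n \alpha_i \| > \frac1{32 b^2}.
\]
\end{cor}

\begin{proof}
Each $\alpha_i$ has the shape \eqref{AlphaDef} in dimension one, so we may assume that $k = 1$. Let $b^v$ be the highest power of $b$ dividing $n$, and let $M$ be the least integer with $b^M > 4n$. Then $M \ge v$ and $b^M \le 4bn$. Applying Lemmas \ref{single}, \ref{pruning} and \ref{real} with $m_1 = M + 1$, we obtain
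\[
2 b^{M+1} \| n \alpha_1 \| > \frac14,
\]
and the result follows.
\end{proof}

\section{The homogeneous problem}
\label{homogeneous}

In this section, we prove Theorem \ref{main}. The $\alpha_i$ are badly approximable by Corollary \ref{bad}.

For the linear independence, suppose that $\br \in \bZ^k$ and $\br \cdot \balp \in \bZ$. Then for each $L \ge 0$ the number
\[
b^{2^L} \sum_{l > L} b^{-2^l} \, \br \cdot \ba_l
\]
is an integer. It tends to zero as $L \to \infty$, so it vanishes for all large $L$. Consequently $\br \cdot \ba_l = 0$ for all large $l$, and admissibility forces $\br = \bzero$.

We come to \eqref{MainIneq}. Let $n$ and $v$ be as in the theorem, put $Q = Q_v$, and let $M$ be the least integer with $b^M > 4n$, noting that $M \ge v$. For each $i$, let $m_i$ be the largest positive integer such that
\[
b^{m_i} \| n \alpha_i \| \le \frac1{8k},
\]
and put $m_i = 0$ if there is none. In either case
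\begin{equation} \label{mLower}
\| n \alpha_i \| > \frac{b^{-m_i}}{8kb}.
\end{equation}

Suppose that $m_1 + \cdots + m_k \ge M + Q$. Lemma \ref{rational} then provides a solution to \eqref{system} supported in $J$, to which we apply Lemma \ref{pruning}. As $1 \notin J$, Lemma \ref{real} gives
\[
\frac12 \le n b^{-M} + 2 \sum_{i :\, m_i \ge 1} b^{m_i} \| n \alpha_i \| < \frac14 + \frac14,
\]
which is absurd. Therefore $m_1 + \cdots + m_k \le M - 1 + Q$. Since $b^{M-1} \le 4n$, multiplying the inequalities \eqref{mLower} yields
\[
\| n \alpha_1 \| \cdots \| n \alpha_k \| > (8kb)^{-k} b^{-(M-1+Q)} \ge \frac1{4n (8kb)^k b^Q}.
\]
Theorem \ref{main} is proved.

\section{The inhomogeneous problem}
\label{inhomogeneous}

We now take $v = 0$. By \eqref{qAlpha}, the number $2 \bq \cdot \balp$ is then very close to an integer. To prove Theorem \ref{shifts}, we show that $2 \bq \cdot \bgam$ is not, except in one degenerate case. Let $K$, $\bc_l$ and $\bgam$ be as in that theorem, and write
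\[
\eta = b^{-K}.
\]
By admissibility, we may fix a power of two $Q \ge Q_0$ so large that $s_1, \ldots, s_k \ge 2K + 4$. Every element of the set $J$ in \eqref{JDef} is then at least $2K+4$.

\begin{lemma} \label{pairing}
Let $x$ and $T$ be as in Lemma \ref{pruning}, with $v = 0$ and $T \subseteq J$, and define $\bq$ by \eqref{qDef}. Then at least one of the following holds:
\begin{enumerate}[(a)]
\item $\| 2 \bq \cdot \bgam \| \ge 3 \eta / 4$;
\item $\gamma_k = 0$, and $\bq = q_k \be_k$ with $q_k \in \bZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
2 \bq \cdot \bgam = \eta \sum_{j \in T} \sum_{l \ge 0} g_{l,j} \, b^{j - 2^l}, \qquad \text{where} \quad g_{l,j} = 2 \bc_l \cdot \bx_j.
\]
By property (i), the number $g_{l,j}$ is either $\pm 2 c_{l,i}$ or $\pm c_{l,i} \pm c_{l,i'}$ with $i \ne i'$. It is therefore an integer with $|g_{l,j}| < b^K$. Let $j_0 = 2^{l_0} \ge 2K+4$ be as in property (v). We separate the terms into three kinds.

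If $j > 2^l$, then $j - 2^l \ge j_0/2 \ge K$, because $j$ is a multiple of $j_0$. These terms are integers.

If $j < 2^l$, then $p = 2^l - j$ is a positive multiple of $j_0$. By property (iv), each such $p$ arises from at most two pairs $(l,j)$. The sum of these terms is therefore at most
\[
2 \sum_{p \ge j_0} b^{-p} \le 4 b^{-j_0} \le \eta/4
\]
in absolute value.

If $j = 2^l$, then $j = j_0$, by property (v). The only term of this kind is $\eta g$, where $g = g_{l_0, j_0}$.

If $g \ne 0$, then $\| \eta g \| \ge \eta$, and (a) follows. Suppose instead that $g = 0$. As the coordinates of $\bc_{l_0}$ are distinct and non-negative, we must have $I_{j_0} = \{ i \}$ and $c_{l_0, i} = 0$ for some $i$. Our hypotheses then give $i = k$ and $\gamma_k = 0$. Every $j \in T$ satisfies $j \ge j_0$, so $I_j = \{ k \}$ and $\bx_j = \pm \be_k$. This is (b).
\end{proof}

\begin{proof} [Proof of Theorem \ref{shifts}]
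Let $n \in \bN$, and write $\delta_i = \| n \alpha_i - \gamma_i \|$. Put $C = 2^{12} b^{K+4}$, and let $M$ be the least integer with $b^M \ge Cn$. Let $m_1, \ldots, m_k$ be any non-negative integers such that
\begin{equation} \label{mChoice}
b^{m_i} \delta_i \le \frac{\eta}{16k} \qquad \text{whenever } m_i \ge 1.
\end{equation}
We claim that
\begin{equation} \label{claim}
m_1 + \cdots + m_k \le M - 1 + Q.
\end{equation}

If not, then Lemmas \ref{rational} and \ref{pruning} provide $x$ and $T$ to which Lemma \ref{pairing} applies. The vector $2 \bq$ has integer coordinates, so \eqref{qSize}, \eqref{qAlpha} and \eqref{mChoice} give
\[
\| 2 \bq \cdot \bgam \| \le n \| 2 \bq \cdot \balp \| + \sum_{i \le k} 2 |q_i| \delta_i \le 2n b^{-M} + \frac{\eta}4 \le \frac{\eta}2.
\]
We are therefore in case (b). By \eqref{qAlpha}, we have $q_k \alpha_k = 1 + bz + \theta$ with $|\theta| \le b^{-M} < 1$, so $q_k \ne 0$ and $m_k \ge 1$. Since $\delta_k = \| n \alpha_k \|$, two applications of Corollary \ref{bad} yield
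\[
\frac1{2^{10} b^4} < |q_k| \, \| q_k \alpha_k \| \cdot n \delta_k \le 2 b^{m_k - M} \cdot n b^{-m_k} \le \frac2C.
\]
This contradicts the choice of $C$, and \eqref{claim} follows.

In particular, no $\delta_i$ is zero, for otherwise \eqref{mChoice} would allow $m_i$ to be arbitrarily large. Choosing each $m_i$ as large as \eqref{mChoice} permits, we have $\delta_i > \eta b^{-m_i}/(16kb)$. As $b^{M-1} < Cn$, we deduce from \eqref{claim} that
\[
n \delta_1 \cdots \delta_k > \Bigl( \frac{\eta}{16kb} \Bigr)^k \frac1{C b^Q}.
\]
The right hand side does not depend on $n$.
\end{proof}

\begin{proof} [Proof of Theorem \ref{explicit}]
Take $k = b = 2$ and $\ba_l = (1, (-1)^l)$. Then $\ba_1 = \bu_1$ and $\ba_2 = \bu_2$, so $Q_0 = 8$. For odd $n$, the right hand side of \eqref{MainIneq} is
\[
2^{-2} \cdot 32^{-2} \cdot 2^{-8} = 2^{-20}.
\]
For the second assertion, apply Theorem \ref{shifts} with $K = 2$ and $\bc_l = (1,0)$.
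\end{proof}

\begin{proof} [Proof of Corollary \ref{many}]
We take $b = 2$, and note that each term of the series $\sum_l 2^{-2^l}$ exceeds the sum of the later terms.

For (i), let $\ba_l = \pm \bu_h$ when $l \equiv h \bmod k$, with arbitrary signs. Then $\balp = \sum_h \xi_h \bu_h$, where
\[
\xi_h = \sum_{l \equiv h \bmod k} \pm 2^{-2^l}.
\]
Choose $K$ with $2^K > 4k$, and let $c_{l,i} \in \{ 2i - 1, 2i \}$ be arbitrary. As these choices vary, the numbers $\xi_1, \ldots, \xi_k, \gamma_1, \ldots, \gamma_k$ range independently over uncountable sets. We may thus choose each in turn to be transcendental over the field generated by its predecessors. The $\bu_h$ form a basis of $\bQ^k$, so $\alpha_1, \ldots, \alpha_k, \gamma_1, \ldots, \gamma_k$ are algebraically independent. Theorems \ref{main} and \ref{shifts} now give the result.

For (ii), let $(\rho_l)_{l \ge 0}$ be a dense sequence in $(0,1)$. For $\tau \in (0,1)$, put
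\[
\alpha(\tau) = \sum_{l :\, \rho_l \ge \tau} 2^{-2^l} - \sum_{l :\, \rho_l < \tau} 2^{-2^l}.
\]
This function is strictly decreasing, so its image is uncountable. Its values are badly approximable, by Corollary \ref{bad}. Let $k \ge 2$ and $0 < \tau_1 < \cdots < \tau_k < \tau_{k+1} = 1$. The vector $(\alpha(\tau_1), \ldots, \alpha(\tau_k))$ has the shape \eqref{AlphaDef}, with $\ba_l = \bu_h$ if $\tau_h \le \rho_l < \tau_{h+1}$ and $\ba_l = -\bu_k$ if $\rho_l < \tau_1$. This sequence is admissible, by density, and Theorem \ref{main} completes the proof.
\end{proof}

\end{document}
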